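\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\Uhl}{\mathrm{Uhl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sHom}{\mathcal{H}om}
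\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fitt}{Fitt}

\begin{document}
\title{Stable cohomology of the moduli spaces of curves and sheaves on 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any curve class on any nonsingular projective 3-fold, we prove that the rational cohomology of the Hilbert scheme of curves stabilizes as the holomorphic Euler characteristic grows. The limit is freely generated by descendents over the cohomology of the Chow variety. We prove the same for moduli spaces of stable sheaves of coprime rank and degree, with the Chow variety replaced by an Uhlenbeck type space. This is a 3-fold analogue of Atiyah--Jones stability. As a consequence, for large Euler characteristic, descendent integrals over the Chow variety determine the Donaldson--Thomas virtual class and virtual cobordism class in rational homology.
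\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Hilbert schemes of curves and descendents}
Fix a class $\beta\in H_2(X,\ZZ)$ on a nonsingular projective 3-fold $X$. Donaldson--Thomas theory counts curves by means of the Hilbert scheme $I_n(X,\beta)$ of subschemes $Z\subset X$ of dimension at most 1 with
\[
\chi(\OO_Z)=n,\qquad [Z]=\beta .
\]
Passing to the underlying cycle gives a map to the Chow variety,
\[
\rho: I_n(X,\beta)\to \Chow(X,\beta).
\]
Write $\FF$ for the structure sheaf of the universal subscheme, and $\pi_X,\pi$ for the two projections of $X\times I_n(X,\beta)$. For $\gamma\in H^*(X)$, the descendents are
\begin{equation}\label{tau}
\tau_i(\gamma)=\pi_*\big(\pi_X^*\gamma\cdot\ch_{2+i}(\FF)\big)\in H^{2i-2+\deg\gamma}(I_n(X,\beta)).
\end{equation}
The classes $\tau_0(\gamma)$ come from the Chow variety, and $\tau_1(1)$ is a number. Let $\DD$ be the free graded-commutative $\QQ$-algebra on the remaining symbols
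\[
\tau_i(\gamma),\qquad i\ge1,\quad 2i-2+\deg\gamma>0,
\]
where $\gamma$ runs over a homogeneous basis of $H^*(X)$.

Descendent integrals are now well studied; see \cite{Pa}, and \cite{AnJ}, \cite{KM} for recent rationality theorems. Much less is known about the groups in which the integration takes place. Pandharipande \cite[Section 0.3]{Pa} asks, for stable pairs, which classes the descendents generate and which relations they satisfy. Our first result answers both questions for the Hilbert scheme in each fixed degree, relative to the Chow variety, once $n$ is large.

\begin{thm}\label{main}
For every $X$, $\beta$ and $k$, there is an integer $n_0$ such that
\[
H^*(\Chow(X,\beta))\otimes\DD\longrightarrow H^*(I_n(X,\beta))
\]
is an isomorphism in degrees $\le k$ for all $n\ge n_0$.
\end{thm}

In particular every Betti number of $I_n(X,\beta)$ is eventually constant, and the Poincar\'e polynomials $p_t$ converge:
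\begin{equation}\label{poincare}
\lim_{n\to\infty}p_t(I_n(X,\beta))=p_t(\Chow(X,\beta))
\prod_{\substack{i,j\ge0\\ i+j>0}}\big(1-(-t)^{i+2j}\big)^{(-1)^{i+1}b_i(X)}.
\end{equation}
No positivity of $X$ or $\beta$ is assumed. The schemes $I_n(X,\beta)$ are typically singular, with many components of different dimensions.

Hartshorne \cite{Ha} proved that the Hilbert schemes of projective space are connected, and Horrocks \cite{Ho} studied their topology by additive group actions. For points on a surface, where the Hilbert scheme is nonsingular, stabilization follows from G\"ottsche's formula \cite{Go}. Stabilization as the dimension of the ambient affine space grows is proved in \cite{HJNTY}.

\subsection{Sheaves of higher rank}
Fix an ample divisor $H$, a rank $r\ge1$, a line bundle $\Lambda$ and a class $c_2\in H^4(X,\ZZ)$. Assume that $r$ is coprime to $c_1(\Lambda)\cdot H^2$. Let $\M_n$ be the projective moduli space of slope stable torsion free sheaves $E$ with
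\[
\operatorname{rk}E=r,\qquad \det E\cong\Lambda,\qquad c_2(E)=c_2,\qquad \chi(E)=-n.
\]
The role of the Chow variety is played by the set $\Uhl$ of pairs $(\E,z)$. Here $\E$ is the isomorphism class of a slope stable reflexive sheaf of rank $r$ and determinant $\Lambda$, and $z$ is an effective 1-cycle with $c_2(\E)+[z]=c_2$. There is a map
\[
\M_n\to\Uhl,\qquad E\mapsto\big(E^{\vee\vee},[E^{\vee\vee}/E]\big).
\]

\begin{thm}\label{rank}
For $n\gg0$ this map is surjective, and the quotient topology on $\Uhl$ is compact, Hausdorff and independent of $n$. For every $k$, descendents define a map
\[
H^*(\Uhl)\otimes\DD\longrightarrow H^*(\M_n)
\]
which is an isomorphism in degrees $\le k$ for all $n\gg0$.
\end{thm}

On surfaces, stabilization as the top Chern class grows is the subject of the conjectures of Atiyah--Jones \cite{AJ} and Coskun--Woolf \cite{CW}. There the moduli spaces become irreducible and increasingly nonsingular, which is not the case on 3-folds. The pairs $(\E,z)$ appear in the compactifications of \cite{Ti} and \cite{GSTW}. Gholampour and Kool \cite{GK} used the double dual map to study Euler characteristics of moduli spaces on 3-folds.

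\subsection{Virtual classes and cobordism}
Shen \cite{Sh} lifted the virtual class of a perfect obstruction theory to algebraic cobordism. For stable pairs and ideal sheaves, he showed that descendents determine its push-forward to a point. The virtual dimension $d=\int_\beta c_1(X)$ does not depend on $n$, so the virtual class eventually lies in the range of Theorem \ref{main}. We can therefore recover the class on the moduli space itself.

\begin{thm}\label{virtual}
For $n\gg0$, the groups $H_j(I_n(X,\beta))$ with $j\le 2d$ are canonically independent of $n$. The images of the virtual class and of the virtual cobordism class in
\[
H_{2d}(I_n(X,\beta))\quad\text{and}\quad H_*(I_n(X,\beta))\otimes\Omega_*(\mathrm{pt})
\]
are determined by the integrals
\begin{equation}\label{integrals}
\int_{[I_n(X,\beta)]^{\vir}}\rho^*\alpha\cdot\prod_j\tau_{i_j}(\gamma_j),\qquad \alpha\in H^*(\Chow(X,\beta)).
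\end{equation}
\end{thm}

The integrals (\ref{integrals}) also make sense for stable pairs. Thus the virtual classes of both theories define elements of one finite dimensional space, the stable homology of the Hilbert scheme in degree $2d$.

\subsection{Quot schemes}
All three theorems come from a result on the fibers of the cycle map. For a coherent sheaf $\E$ on $X$ and an effective 1-cycle $z$, let
\[
Q_n(\E,z)=\{K\subset\E:\ \dim \E/K\le1,\ [\E/K]=z,\ \chi(\E/K)=n\}.
\]
This is a closed subvariety of a Quot scheme. Formula (\ref{tau}), applied to the universal quotient, defines a homomorphism from $\DD$ to its cohomology.

\begin{thm}\label{quot}
Fix $k$ and $\delta$, and a bounded family of nonzero torsion free sheaves on $X$. There is an integer $n_0$ such that
\[
\DD\longrightarrow H^*(Q_n(\E,z))
\]
is an isomorphism in degrees $\le k$ for all $\E$ in the family, all $z$ of degree $\le\delta$, and all $n\ge n_0$.
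\end{thm}

So the stable cohomology of a fiber depends neither on $\E$ nor on the singularities and multiplicities of $z$. The independence of multiplicities was suggested by Gaitsgory's theorem on the contractibility of spaces of rational maps \cite{Ga}, although we do not use that theorem. Our method works with rational coefficients and gives no explicit value for $n_0$.

\subsection{Plan of the paper}
The proof compares Quot schemes through closed embeddings whose complements have no compactly supported cohomology in low degrees. Section 1 sets up this method and treats the trivial bundle of large rank. Section 2 proves the main local vanishing theorem. In Section 3 we deduce Theorem \ref{quot}, by induction first on $k$ and then on $\delta$. Theorems \ref{main}--\ref{virtual} are proved in Section 4, which ends with examples.

\subsection{Notation}
The ground field is $\CC$, and $X$ is connected. Degrees refer to a fixed very ample $\OO(1)$. A variety is a reduced quasi-projective scheme, possibly reducible, and all parameter spaces carry the reduced structure. Homology and cohomology have $\QQ$-coefficients and refer to the classical topology. The cycle of a flat family of sheaves varies continuously, since its Chow form varies algebraically.

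We write $\len$ for length, $\hom$ for $\dim\Hom$, and $\Fitt$ for the 0th Fitting ideal. For $T$ of finite length, $T^*$ is its Matlis dual. Thus $\hom(K,T)=\len(K\otimes T^*)$. A quantity is \emph{bounded} if it has a bound depending only on the fixed integers and bounded families under consideration. The threshold in ``$n\gg0$'' is always bounded in this sense.

\section{Quot schemes and cohomology with compact support}
\subsection{Small varieties}
\begin{definition}
A variety $Y$ is \emph{$k$-small} if $H^i_c(Y)=0$ for all $i\le k$. The variety $Q_n(\E,z)$ is \emph{$k$-tautological} if $\DD\to H^*(Q_n(\E,z))$ is an isomorphism in degrees $\le k$.
\end{definition}

The following facts will be used constantly.

\begin{lem}\label{small}
A variety $Y$ is $k$-small in each of the following cases:
\begin{enumerate}
\item there is a Zariski semicontinuous function $Y\to\ZZ$ with finitely many values, all of whose level sets are $k$-small;
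\item there is a continuous map from $Y$ to a variety, all of whose fibers are $k$-small;
\item a unipotent group acts on $Y$, and every orbit has dimension $>k$.
\end{enumerate}
Let $Y'$ be a closed subvariety of a projective variety $Y$. If $Y\setminus Y'$ is $(k+1)$-small, then $H^*(Y)\to H^*(Y')$ is an isomorphism in degrees $\le k$. If it is an isomorphism in degrees $\le k$, then $Y\setminus Y'$ is $k$-small.
\end{lem}

\begin{proof}
Case (1) and the last two assertions follow from the long exact sequence of a closed subset. Case (2) follows from the Leray spectral sequence with compact support. In case (3), Rosenlicht's theorem gives a nonempty invariant open subset with a geometric quotient. The orbits are affine spaces, so this subset is $k$-small by (2). We conclude by Noetherian induction.
\end{proof}

Suppose that $\E'\subset\E$ has a quotient of dimension $\le1$, with cycle $z'\le z$ and Euler characteristic $n'$. The condition $K\subset\E'$ defines a closed subvariety
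\begin{equation}\label{sub}
Q_{n-n'}(\E',z-z')\subset Q_n(\E,z).
\end{equation}
The universal quotients differ in $K$-theory by a class pulled back from $X$. The generators of $\DD$ have positive degree, so (\ref{sub}) is compatible with the maps from $\DD$.

\subsection{Extensions}\label{ext}
Consider an exact sequence
\[
0\to\E_1\to\E\to\E_2\to0 .
\]
For $K\subset\E$, let $K_1=K\cap\E_1$ and let $K_2$ be the image of $K$ in $\E_2$. On the open part of a Quot scheme of $\E$ where $\E_2/K_2$ has finite length, this length is upper semicontinuous. On each level set the sheaves $\E_2/K_2$ form a flat family, hence so do the sheaves $\E_1/K_1$. So $K\mapsto(K_1,K_2)$ is a morphism there. Its fiber parametrizes the lifts of $K_2\subset\E_2$ to $\E/K_1$. It is therefore empty or an affine space of dimension
\begin{equation}\label{fiber}
\hom(K_2,\E_1/K_1).
\end{equation}
The same holds for submodules of finite colength over a complete local ring.

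\begin{lem}\label{homlen}
For sheaves $K$ and $T$ on $X$ with $T$ of finite length, we have
\[
\hom(K,T)\ge\operatorname{rk}(K)\cdot\len T.
\]
\end{lem}

\begin{proof}
We may assume that $T$ is supported at one point. By translation in \'etale coordinates, it deforms to a sheaf supported where $K$ is locally free. Equality holds there, and $\hom$ is upper semicontinuous.
\end{proof}

\subsection{The trivial bundle of large rank}
\begin{prop}\label{trivial}
Let $n>k\ge0$, $s>n+k+1$ and $r=ns$. Then $Q_n(\OO^r,0)$ is $k$-tautological.
\end{prop}

\begin{proof}
Let $\sigma:Q_n(\OO^r,0)\to\operatorname{Sym}^nX$ be the support map. Its fiber over $\sum a_jx_j$ is the product of the punctual Quot schemes of length $a_j$ at $x_j$. The punctual Quot scheme of length $a$ at $x$ contains the Grassmannian of $a$-dimensional quotients of $\OO^r/\m_x\OO^r=\CC^r$. Apply Section \ref{ext} with $\E_2=\CC^r$. Off the Grassmannian we have $\E_1/K_1\ne0$ and $\dim K_2\ge r-a$, so (\ref{fiber}) exceeds $k+1$. Hence in degrees $\le k$ the cohomology of the punctual Quot scheme is the polynomial ring on the Chern classes of the tautological bundle of rank $a$.

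Direct sum defines a map
\[
\iota: Z=Q_1(\OO^s,0)^n=(X\times\PP^{s-1})^n\longrightarrow Q_n(\OO^r,0).
\]
The fiber of $\sigma\iota$ over $\sum a_jx_j$ is a disjoint union of copies of $(\PP^{s-1})^n$. The group $S_n$ permutes them transitively, with stabilizer $\prod S_{a_j}$. By the splitting principle and proper base change, restriction followed by averaging,
\[
R\sigma_*\QQ\to\big(R(\sigma\iota)_*\QQ\big)^{S_n},
\]
is an isomorphism on cohomology sheaves in degrees $\le k$. So in these degrees
\[
H^*(Q_n(\OO^r,0))\cong(B^{\otimes n})^{S_n},\qquad B=H^*(X)[u],\quad\deg u=2.
\]

For $b\in B$, let $p(b)\in B^{\otimes n}$ be the sum of the pull-backs of $b$ from the $n$ factors. By Grothendieck--Riemann--Roch for the diagonal, $\tau_i(\gamma)$ restricts to
\[
p\big(\gamma\cdot[e^u\,\mathrm{Td}(X)^{-1}]_{2i-2}\big),
\]
where the subscript denotes the part of that degree. As $\tau_i(\gamma)$ runs over the generators of $\DD$, the arguments of $p$ form a basis of $B^{>0}$, by triangularity in $u$. Finally, $p$ induces an isomorphism from the free graded-commutative algebra on $B^{>0}$ to $(B^{\otimes n})^{S_n}$ in degrees $\le n$. This classical fact follows by filtering tensors by the number of factors of positive degree.
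\end{proof}

\subsection{Surjectivity conditions}
Write $(*)_{k,\delta}$ for the statement of Theorem \ref{quot} for given $k$ and $\delta$ and all bounded families. It is vacuous for $k=-1$.

\begin{prop}\label{open}
Assume $(*)_{k,\delta}$. Let $\E$ vary in a bounded family of torsion free sheaves, let $\E\to W$ be a surjection with $W\ne0$, and let $\deg z\le\delta$. Then
\[
\{K\in Q_n(\E,z):\ K\to W\text{ is surjective}\}
\]
is $k$-small for $n\gg0$.
\end{prop}

\begin{proof}
Put $Q=Q_n(\E,z)$, and let $Y\subset Q$ be the closed complement of the set in question. Let $P$ be the nonempty projective variety of length one quotients of $W$. Each $p\in P$ gives a subsheaf $\E_p\subset\E$ of colength one. Set
\[
Y_a=\{(K,p_0,\dots,p_a):\ K\subset\E_{p_0}\cap\dots\cap\E_{p_a}\}\subset Q\times P^{a+1}.
\]
Then $Y_\bullet$ and $Q\times P^{\bullet+1}$ are the \v{C}ech nerves of the proper surjections $Y_0\to Y$ and $Q\times P\to Q$. Cohomological descent for proper surjections \cite[Section 5.3]{De} gives a spectral sequence
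\[
E_1^{a,i}=H^i_c\big((Q\times P^{a+1})\setminus Y_a\big)\ \Longrightarrow\ H^{a+i}_c(Q\setminus Y).
\]
A fiber of $(Q\times P^{a+1})\setminus Y_a$ over $P^{a+1}$ is the complement of an inclusion (\ref{sub}), with $\E'$ of colength at most $a+1$. For $a\le k$ these $\E'$ form a bounded family. Both sides of (\ref{sub}) are then $k$-tautological for $n\gg0$, so the fiber is $k$-small. Hence $E_1^{a,i}=0$ for $a,i\le k$.
\end{proof}

\section{Punctual Quot schemes: derivations, orbits and vanishing}
\subsection{The vanishing theorem}
Let $\E$ vary in a bounded family of nonzero torsion free sheaves, and let $x\in X$. Local coordinates identify the completed local ring at $x$ with $R=\CC[[x_1,x_2,x_3]]$. We write $\m$ for the maximal ideal and $M$ for the completed stalk of $\E$. For an $R$-module $T$ of finite length, put
\[
V_b(M,T)=\{(K,\varphi):\ K\subset M,\ \len(M/K)=b,\ \varphi\in\Hom(K,T)\}.
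\]
Passing to the graph $\Gamma\subset M\oplus T$ of $\varphi$ identifies this with the open subset $\{\Gamma\cap T=0\}$ of a punctual Quot scheme.

\begin{thm}\label{local}
For all $k$ and $a$ there is a bounded $b_0$ such that $V_b(M,T)$ is $k$-small whenever $b\ge b_0$ and $1\le\len T\le a$.
\end{thm}

The idea is that a submodule with many generators has many maps $\varphi$, while one with few generators should have a large orbit under formal coordinate changes. The second expectation can fail when $M/K$ is spread along a curve on which $M$ is not locally free. We handle this case with the automorphisms of a surface through that curve.

\subsection{Four algebraic lemmas}
For an ideal $J$ of a power series ring, $\partial J$ denotes the set of first partial derivatives of its elements, and $\ord J$ is the least order of an element.

\begin{lem}\label{diff}
If $\fb\cdot\partial J\subset J$ and $\ord J\le\nu$, then $\fb^\nu\subset J$.
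\end{lem}

\begin{proof}
For $f\in(J:\fb)$ and $b,b'\in\fb$ we have
\[
bb'\,\partial_i f=b'\,\partial_i(bf)-(\partial_i b)\,b'f\in J.
\]
So $(J:\fb)$ satisfies the first hypothesis as well. Inductively $\partial(J:\fb^i)\subset(J:\fb^{i+1})$. Some derivative of order $\le\nu$ of an element of $J$ is a unit, so $1\in(J:\fb^\nu)$.
\end{proof}

\begin{lem}\label{plane}
Let $J\subset\CC[[u,v]]$ be a nonzero ideal with $g$ generators. If $\m^c\cdot\partial J\subset J$, then $\ord J\le gc(c+1)/2$.
\end{lem}

\begin{proof}
By Lemma \ref{diff}, $J$ has finite colength. Consider the ideal $J'=J+\partial_uJ$. The module $J'/J$ has $g$ generators and is killed by $\m^c$, so its length is at most $gc(c+1)/2$.

Order monomials by degree and then lexicographically, and call the least monomial of a series its initial monomial. For each $j<\ord J$, take the least $i$ such that $u^iv^j$ is the initial monomial of some $f\in J$. Then $i\ge1$, and $u^{i-1}v^j$ is the initial monomial of $\partial_uf$. It is not the initial monomial of any element of $J$. Hence $\len(J'/J)\ge\ord J$.
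\end{proof}

For $y\in R$, the derivations $\theta_{ij}=(\partial_iy)\partial_j-(\partial_jy)\partial_i$ descend to $R/(y)$. If $y\in\m$ has an isolated singularity, then $R/(y)$ is a normal domain.

\begin{lem}\label{surface}
For all $c$ and $e$ there is $c'$ with the following property. Let $y\in\m^e$ satisfy $\m^c\subset(y,\partial_1y,\partial_2y,\partial_3y)$, and let $f\notin\m^e$. If an ideal $J\subset R$ contains $y$ and $\m^cf$ and is stable under all $\m^c\theta_{ij}$, then $\m^{c'}\subset J$.
\end{lem}

\begin{proof}
Otherwise there are triples $(y_l,f_l,J_l)$ satisfying the hypotheses with $\m^l\not\subset J_l$. Choose a nonprincipal ultrafilter on the indices, and let $\kappa$ be the corresponding ultrapower of $\CC$. Taking classes of coefficients gives a surjective ring homomorphism
\[
\prod_lR\longrightarrow\kappa[[x_1,x_2,x_3]]
\]
which commutes with the $\partial_i$. The images $y,f,J$ of $(y_l)$, $(f_l)$, $\prod J_l$ satisfy the same hypotheses over $\kappa$.

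If $\m^{c'}\subset J$ for some $c'$, then $\m^{c'}\subset J_l+\m^{c'+1}$ for infinitely many $l$. This is impossible by Nakayama's lemma. So $J$ has a minimal prime $\fp\ne\m$. It contains $y$ and $f$. Since $(y)$ is prime and $f\notin(y)$, the height of $\fp$ is 2.

In characteristic zero, a derivation which preserves an ideal preserves its minimal primes \cite{Se}. So $\fp$ is stable under $\m^c\theta_{ij}$, hence under $\theta_{ij}$. By the Jacobian criterion, the differentials of the elements of $\fp$ span a space of rank 2 modulo $\fp$. Also $dy\not\equiv0$ modulo $\fp$. So $dy\wedge dg\not\equiv0$ for some $g\in\fp$, which means that some $\theta_{ij}(g)\notin\fp$. This is a contradiction.
\end{proof}

\begin{lem}\label{socle}
Let $A=R/(y)$ have an isolated singularity. Let $L\ne0$ be a finitely generated torsion free $A$-module, and let $N$ be an $A$-module of finite length. If $\hom(L,N)\le k$, then $\len N\le k^5\ord y$.
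\end{lem}

\begin{proof}
Assume $N\ne0$. Since $\len(L\otimes N^*)\le k$, the module $N^*$ has at most $k$ generators, and $\m^k$ kills $L\otimes N^*$. Put $\ff=\Fitt(N^*)$.

Let $V$ be a discrete valuation ring of the fraction field dominating $A$. The module $L\otimes V$ surjects onto $V$, so $\m^k$ kills $N^*\otimes V$. Hence $\m^{k^2}V\subset\ff V$. By the valuative criterion, $\m^{k^2}$ lies in the integral closure of $\ff$. As $A$ is Cohen--Macaulay of dimension 2, the Hilbert--Samuel multiplicities satisfy
\[
\len(A/\ff)\le \operatorname{mult}(\ff)\le \operatorname{mult}(\m^{k^2})=k^4\ord y.
\]
Finally, $N^*$ is a quotient of $(A/\ff)^k$.
\end{proof}

\subsection{Unipotent actions}\label{groups}
Let $A$ be $R$ or $R/(y)$, and let $S$ be a finitely generated $A$-module. Let $\fD(S)$ be the $A$-module of pairs $(\theta,\nabla)$, where $\theta\in\Der_\CC(A)$ and $\nabla:S\to S$ is a $\CC$-linear map with
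\[
\nabla(fs)=f\nabla(s)+\theta(f)s .
\]
We call $\theta$ the symbol. Elements of symbol zero are the endomorphisms of $S$.

Let $\fa(S)$ be the ideal of those $w\in A$ for which multiplication by $w$ on $S$ factors through a free $A$-module. It cuts out the locus where $S$ is not locally free. Write $ws=\sum\lambda_i(s)s_i$ with $\lambda_i\in S^\vee$. Then $s\mapsto\sum\theta(\lambda_i(s))s_i$ has symbol $w\theta$. So
\begin{equation}\label{symbols}
\text{every element of }\fa(S)\Der(A)\text{ is a symbol.}
\end{equation}

For an ideal $\fb\subset\m^2$, the module $\fb\fD(S)$ is a Lie algebra which maps $\m^jS$ into $\m^{j+1}S$. Its exponential $G(\fb,S)$ consists of semilinear automorphisms of $S$. It acts on each punctual Quot scheme of $S$ through a unipotent algebraic group.

The stabilizer of a submodule $L$ in $\fb\fD(S)$ is an $A$-submodule, whose colength is the dimension of the orbit. Therefore
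\begin{equation}\label{orbit}
\dim G(\fb,S)\cdot L\le k\quad\Longrightarrow\quad L\text{ is stable under }\m^k\fb\,\fD(S).
\end{equation}
If $(\theta,\nabla)$ preserves $L$, then $\theta$ preserves $\Ann(S/L)$, by the Leibniz rule.

\subsection{An auxiliary surface}
Choose generators $\lambda_1,\dots,\lambda_g$ of $M^\vee$. Given $y\in\m$, put $A=R/(y)$, and let $\overline M$ be the image of
\[
(\lambda_1,\dots,\lambda_g):M\to A^g .
\]

\begin{lem}\label{uniform}
There is a bounded $c_0$ such that $M$ and $M^\vee$ have at most $c_0$ generators, and $\len R/(\fa(M)+(\ell))\le c_0$ for a general linear form $\ell$. For each $e\ge2$, there are a bounded $c_1$ and an element $y\in\m^e$ such that
\[
\m^{c_1}\subset(y,\partial_1y,\partial_2y,\partial_3y),\qquad y^{c_1}\in\fa(M),\qquad \m^{c_1}A\subset\fa(\overline M).
\]
Here $\overline M$ is regarded as an $A$-module.
\end{lem}

\begin{proof}
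First fix $(\E,x)$. A torsion free sheaf on $X$ is locally free outside a closed set $\Delta$ of dimension $\le1$. This gives $c_0$. Let $y$ be a general linear combination of generators of $\m^eI_\Delta$ in the algebraic local ring. Near $x$, the surface $y=0$ is nonsingular off $\Delta\cup\{x\}$ by Bertini's theorem. It is nonsingular at the generic point of each curve of $\Delta$, since $y$ is nonzero in the conormal space there. So its singularity is isolated, and $A$ is normal. The torsion free $A$-module $\overline M$ is then locally free off the closed point. This gives $c_1$.

The argument works over any algebraically closed field of characteristic zero. Apply it at a geometric generic point of a finite type parameter space of pairs $(\E,x)$. Each required inclusion is expressed by finitely many identities between algebraic functions and homomorphisms. These spread out over a dense open subset of a finite cover. After shrinking, the formation of $M^\vee$ and $\overline M$ commutes with specialization, by generic flatness. Noetherian induction now bounds $c_0$ and $c_1$.
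\end{proof}

\subsection{Proof of Theorem \ref{local}}
For $K\subset M$, let $J(K)\subset R$ be the ideal generated by all $\lambda(s)$ with $\lambda\in M^\vee$ and $s\in K$. We divide $V_b(M,T)$ into strata and apply Lemma \ref{small}. There are four steps.

\medskip
\noindent\textit{Step 1. There is a bounded $e\ge2$ such that the closed subset $\{J(K)\subset\m^e\}$ is $k$-small for every $b$.}

Stratify by $\hom(K,T)$. If this exceeds $k$, the fibers over $K$ are $k$-small. Otherwise $K$ has at most $k$ generators, since $T\ne0$.

The group $G(\m^{a+2},M)$ acts on $M\oplus T$, trivially on $T$. It preserves $\hom(K,T)$ and $\ord J(K)$. Suppose that the orbit of $K$ has dimension $\le k$. For $(\theta,\nabla)\in\fD(M)$ and $\lambda\in M^\vee$, the map $\theta\lambda-\lambda\nabla$ is again in $M^\vee$. So $\theta$ preserves $J(K)$ whenever $\nabla$ preserves $K$. By (\ref{symbols}) and (\ref{orbit}),
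\[
\m^{k+a+2}\fa(M)\cdot\partial J(K)\subset J(K).
\]
The nonzero ideal $J(K)$ has at most $kc_0$ generators. Restrict it to a general plane $\ell=0$. Its order does not change, and the image of $\fa(M)$ contains $\m^{c_0}$. So Lemma \ref{plane} bounds $\ord J(K)$. Take $e$ larger than this bound. Then all orbits in the remaining strata have dimension $>k$.

\medskip
We now fix $e$, and choose $y$ as in Lemma \ref{uniform}. It remains to treat the open subset $V^\circ=\{J(K)\not\subset\m^e\}$. We apply Section \ref{ext} to
\[
0\to M_1\to M\oplus T\to\overline M\to0 .
\]
For a graph $\Gamma$, let $\overline\Gamma$ be its image in $\overline M$, and put
\[
\Gamma_1=\Gamma\cap M_1,\qquad T_1=M_1/\Gamma_1,\qquad N=\ker(y:T_1\to T_1).
\]
Since $T\subset M_1$, the condition $\Gamma\cap T=0$ depends only on $\Gamma_1$. Since $y\in\m^e$, the condition defining $V^\circ$ is
\begin{equation}\label{shallow}
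\overline\Gamma\not\subset\m^eA^g .
\end{equation}
We stratify $V^\circ$ by $\len T_1$ and then by $\len N$.

\medskip
\noindent\textit{Step 2. There is a bounded $\nu$ such that the strata with $\len N>\nu$ are $k$-small.}

The nonempty fibers of $\Gamma\mapsto(\Gamma_1,\overline\Gamma)$ are affine spaces of dimension
\[
\hom_R(\overline\Gamma,T_1)=\hom_A(\overline\Gamma,N).
\]
We have $\ord y\le c_1+1$. By Lemma \ref{socle}, we may take $\nu=k^5(c_1+1)$.

\medskip
\noindent\textit{Step 3. There is a bounded $\nu'$ such that the strata with $\len N\le\nu$ and $\len T_1>\nu'$ are $k$-small.}

The group $G(y\m^a,M)$ acts on $M\oplus T$. It preserves $M_1$ and the ideal $(y)$, and acts trivially on $T$ and $\overline M$. So it preserves every stratum. Suppose that the orbit of $\Gamma$ has dimension $\le k$. As in (\ref{orbit}), the submodules $\Gamma$ and $\Gamma_1$ are then stable under $y\m^{a+k}\fD(M)$. Hence
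\[
\fb\cdot\partial\Ann(T_1)\subset\Ann(T_1),\qquad\fb=y\,\m^{a+k}\fa(M).
\]
We have $\len(T_1/yT_1)=\len N\le\nu$, so $\m^\nu\subset\Fitt(T_1)+(y)$. Since $\m^\nu\not\subset\m^{\nu+1}+(y)$, the ideal $\Fitt(T_1)\subset\Ann(T_1)$ has order $\le\nu$. By Lemma \ref{diff}, $\fb^\nu$ kills $T_1$.

Now $y^{1+a+k+c_1}\in\fb$, so a bounded power of $y$ kills $T_1$. Filtering by the powers of $y$ gives
\[
\len T_1\le\nu':=\nu^2(1+a+k+c_1).
\]
In the strata with $\len T_1>\nu'$, all orbits therefore have dimension $>k$.

\medskip
\noindent\textit{Step 4. For $b\gg0$, the strata with $\len N\le\nu$ and $\len T_1\le\nu'$ are $k$-small.}

It suffices to treat the fiber over a fixed $\Gamma_1$. Let $S$ be the kernel of $y$ on $(M\oplus T)/\Gamma_1$. The snake lemma gives an exact sequence of $A$-modules
\[
0\to N\to S\to\overline M\to T_1/yT_1 .
\]
So $N$ is the torsion submodule of $S$, and $\m^\nu\overline M\subset S/N$. The module $L=\Gamma/\Gamma_1\cong\overline\Gamma$ is killed by $y$. Thus the fiber consists of the submodules $L\subset S$ of a fixed colength such that $L\cap N=0$ and (\ref{shallow}) holds.

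The group $G(\m^e,S)$ preserves $N$ and acts trivially on $S/\m^eS$, so it acts on the fiber. Suppose that the orbit of $L$ has dimension $\le k$, and put $J=\Ann(S/L)$. We check the hypotheses of Lemma \ref{surface}.

For $u,u'\in\m^\nu$ and $w\in\m^{c_1}$, multiplication by $wuu'$ on $S$ is the composition
\[
S\longrightarrow\overline M\xrightarrow{\ w\ }\overline M\xrightarrow{\ u\ }S/N\xrightarrow{\ u'\ }S .
\]
Hence $\m^{c_1+2\nu}\subset\fa(S)$. By (\ref{symbols}) and (\ref{orbit}), $J$ is stable under $\m^{k+e+c_1+2\nu}\Der(A)$.

By (\ref{shallow}) there are $s\in L$ and $\lambda\in S^\vee$ with $f=\lambda(s)\notin\m^e$. Apply (\ref{orbit}) to the endomorphisms $\lambda(\,\cdot\,)s'$, $s'\in S$. We obtain $\m^{k+e}f\subset J$.

Lemma \ref{surface}, applied to the preimage of $J$ in $R$, gives $\m^{c'}S\subset L$ with $c'$ bounded. Then $\m^{c'+\nu}\overline M\subset\overline\Gamma$, and
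\[
b+\len T=\len T_1+\len(\overline M/\overline\Gamma)\le\nu'+\len(M/\m^{c'+\nu}M).
\]
The right side is bounded. For larger $b$, all orbits in the fiber have dimension $>k$. This completes the proof. \qed

\section{Quot schemes of points and curves}
\subsection{Zero-dimensional quotients}
\begin{prop}\label{points}
The statement $(*)_{k,0}$ holds for all $k$.
\end{prop}

\begin{proof}
We use induction on $k\ge0$, and assume $(*)_{k-1,0}$. For each $n>k$ choose $r$ as in Proposition \ref{trivial}. The closed embeddings
\[
Q_n(\E,0)\ \subset\ Q_n(\E\oplus\OO^r,0)\ \supset\ Q_n(\OO^r,0)
\]
are compatible with the universal quotients. So it suffices to show that both complements are $(k+1)$-small for $n\gg0$, with a threshold independent of $r$.

For the right embedding, apply Section \ref{ext} with $\E_1=\E$ and $\E_2=\OO^r$. On the complement $\E_1/K_1\ne0$. By Lemma \ref{homlen}, the dimension (\ref{fiber}) is at least $r>k+1$.

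For the left embedding, take $\E_1=\OO^r$ and $\E_2=\E$. On the complement, $T=\OO^r/K_1$ has length $a\ge1$. The fiber over a fixed $K_1$ is
\[
Y=\{(K,\varphi):\ K\in Q_{n-a}(\E,0),\ \varphi\in\Hom(K,T)\}.
\]
If $a>k+1$, then $Y$ is $(k+1)$-small by Lemma \ref{homlen}. Assume $a\le k+1$, and let $\Sigma$ be the support of $T$. Stratify $Y$ by the lengths $b_x$ of $\E/K$ at the points $x\in\Sigma$. The strata are
\[
\prod_{x\in\Sigma}V_{b_x}(\widehat\E_x,T_x)\ \times\ Q^\circ_{n'},\qquad n'=n-a-\sum_x b_x,
\]
where $Q^\circ_{n'}\subset Q_{n'}(\E,0)$ consists of the quotients supported off $\Sigma$.

If some $b_x$ is large, the stratum is $(k+1)$-small by Theorem \ref{local}. Otherwise $n'$ is large. The set $Q^\circ_{n'}$ is defined by the surjectivity of $K\to\E|_\Sigma$, so it is $(k-1)$-small by Proposition \ref{open}. Each $V_{b_x}$ is 1-small, since its fibers over $K$ are nonzero vector spaces. By the K\"unneth formula, the compactly supported cohomology of the stratum lies in degrees $\ge k+2$.
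\end{proof}

\subsection{An estimate on curves}
Let $\deg z\le\delta$, and let $C$ be a component of $z$ of multiplicity $m$. A sheaf $F$ of dimension 1 with cycle $z$ has a unique pure quotient with cycle $mC$. We denote it by $F^C$.

In a flat family with constant cycle $z$, the function $\chi(F^C)$ is semicontinuous. Indeed, $\{\chi(F^C)\le c\}$ is the image of the projective relative Quot scheme of quotients with cycle $mC$ and Euler characteristic $\le c$. Over the level set $\{\chi(F^C)=c\}$ this Quot scheme has one-point fibers. So $F^C$ varies continuously on each level set.

We use Grothendieck's boundedness lemma \cite[Lemma 1.7.9]{HL} in the following form. Consider the quotients of dimension $\le1$ and degree $\le\delta$ of a bounded family of sheaves. Their Euler characteristics are bounded below, and those with Euler characteristic bounded above form a bounded family. The curves $C$ also form a bounded family.

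\begin{lem}\label{estimate}
Let $W$ be a torsion free $\OO_C$-module of rank one from a bounded family, and let $W'\subset W$ have colength $j$. Let $F$ be a quotient with cycle $z$ of a sheaf from a bounded family. If $\hom(W',F)\le k$, then $j+\chi(F^C)$ is bounded above.
\end{lem}

\begin{proof}
Let $\widetilde\OO$ be the normalization of $\OO_C$, and let $\fc$ be the conductor. A torsion free $\OO_C$-module of rank $i$ is locally generated by $i\deg C$ elements. Put $L=W'\widetilde\OO$, an invertible $\widetilde\OO$-module.

We first show that $\hom(W',F^C)$ is bounded. Let $F'$ be the kernel of $F\to F^C$, let $T\subset F'$ be the maximal subsheaf of finite length, and put $\ff=\Fitt(T^*)$. We have $\len(W'\otimes T^*)\le k$, and $\widetilde\OO\otimes W'$ surjects onto $L$. Hence
\[
\len(\widetilde\OO/\ff\widetilde\OO)=\len(L\otimes T^*)\le k\deg C .
\]
Write $z=mC+\sum m_iC_i$, and put $\fb=\ff\cdot\prod I_{C_i}^{m_i}$. This ideal kills $F'$. The ideal $\fb\OO_C$ contains $\fb\fc$, so it has bounded colength. Now consider
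\[
0\to\sHom(W',F')\to\sHom(W',F)\to\sHom(W',F^C)\to\mathcal{E}xt^1(W',F').
\]
The first sheaf has finite support, and the last is killed by $\fb$. The sheaf $\mathcal H=\sHom(W',F^C)$ is a torsion free $\OO_C$-module of rank $\le m$. Therefore
\[
\hom(W',F^C)\le k+\len(\mathcal H/\fb\mathcal H),
\]
which is bounded.

Next we bound the same number from below. Put $c=\chi(F^C)$, and let $c_{\min}$ be a uniform lower bound for $c$. Let $G_i\subset F^C$ be the subsheaf killed by $I_C^i$, so that $G_m=F^C$. Choose a bounded $t$ with $I_C(t)$ globally generated. Multiplication by products of its sections embeds $G_i/G_{i-1}$ in a bounded number of copies of $G_1((i-1)t)$. A bounded twist of $F^C$ has Euler characteristic at least $c-c_{\min}+1$. Hence there are bounded $t_1$ and $B$ with
\[
h:=h^0(G_1(t_1))\ge(c-c_{\min}+1)/B .
\]
The rank of $G_1$ is at most $m$. So some nonzero section vanishes on a divisor $D$ consisting of $\lfloor(h-1)/m\rfloor$ nonsingular points of $C$. It gives an injection $\OO_C(D)(-t_1)\to F^C$.

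Since $\fc L\subset W'$, the number $\deg L+j$ is bounded above. Since $\fc L^{-1}\subset\sHom(W',\OO_C)$, Riemann--Roch on the normalization gives a bounded $B'$ with
\[
\hom(W',F^C)\ge j+\deg D-B' .
\]
Thus $j$ and $h$ are bounded, and so is $c$.
\end{proof}

\subsection{Proof of Theorem \ref{quot}}
We prove $(*)_{k,\delta}$ for all $k$ by induction on $\delta$. The case $z=0$ is Proposition \ref{points}. Let $C$ be a component of $z$ of multiplicity $m$. Choose an exact sequence
\[
0\to\E_1\to\E\to W\to0,
\]
where $W$ is a torsion free $\OO_C$-module of rank one. By spreading out as in Lemma \ref{uniform}, we can take $W$ and $\E_1$ in bounded families.

By induction, the closed subvariety
\[
Q_{n-\chi(W)}(\E_1,z-C)\subset Q_n(\E,z)
\]
is $k$-tautological for $n\gg0$. It suffices to show that its complement $U$ is $(k+1)$-small.

For $K\in U$, the image $W'$ of $K$ in $W$ is nonzero, so it has finite colength $j$. Put $F=\E/K$ and $F_1=\E_1/(K\cap\E_1)$. There is an exact sequence
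\[
0\to F_1\to F\to W/W'\to0,
\]
so $F_1$ also has cycle $z$. We stratify $U$ by $j$ and then by $c=\chi(F_1^C)$.

\medskip
\noindent\textit{Step 1. The strata with $j+c$ large.}

Both $j$ and $c$ depend only on the pair $(K\cap\E_1,W')$. By Section \ref{ext}, the nonempty fibers over such pairs are affine spaces of dimension $\hom(W',F_1)$. By Lemma \ref{estimate}, there is a bounded $B$ such that this dimension exceeds $k+1$ whenever $j+c>B$. These strata are $(k+1)$-small for every $n$.

\medskip
\noindent\textit{Step 2. The strata with $j+c\le B$.}

Since $c$ is bounded below, $j$ is bounded. The sheaf $F_1^C$ is the image of $\E_1$ in $F^C$, and its colength there is at most $j$. So $\chi(F^C)\le B$, and
\[
K^C=\ker(\E\to F^C)
\]
varies in a bounded family. Stratify further by $\chi(F^C)$, and consider the continuous map $K\mapsto(K^C,W')$. This pair determines $j$, $c$ and $\chi(F^C)$.

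Fix a pair in the image. Let $\E'$ be the intersection of $K^C$ with the preimage of $W'$ in $\E$. It has colength at most $j$ in $K^C$, so it lies in a bounded family of torsion free sheaves. It surjects onto $W'$, and the fiber over the pair is exactly
\[
\{K\in Q_{n'}(\E',z-mC):\ K\to W'\text{ is surjective}\},\qquad n'=n-\chi(\E/\E').
\]
The difference $n-n'$ is bounded, and $\deg(z-mC)<\delta$. By induction and Proposition \ref{open}, this fiber is $(k+1)$-small for $n\gg0$. Hence so is $U$. \qed

\section{Moduli spaces: stable cohomology and virtual classes}
\subsection{Proof of Theorem \ref{main}}\label{LH}
The map $\rho$ is proper, and its fiber over $z$ is $Q_n(\OO_X,z)$. Choose a basis of the part $\DD^{\le k}$ of degree $\le k$. The corresponding classes on $I_n(X,\beta)$ define a morphism in the derived category of sheaves on the Chow variety,
\[
\bigoplus_{i\le k}\DD^i\otimes\QQ[-i]\longrightarrow R\rho_*\QQ .
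\]
By proper base change and Theorem \ref{quot}, it is an isomorphism on cohomology sheaves in degrees $\le k$ for $n\gg0$. Here we use that the threshold does not depend on $z$. The cone lies in degrees $>k$, and the theorem follows by taking hypercohomology. \qed

\subsection{Proof of Theorem \ref{rank}}
Let $(\E,z)\in\Uhl$. Then $c_2(\E)\cdot H\le c_2\cdot H$, and the Bogomolov inequality bounds the degree of $z$. Slope stable reflexive sheaves with fixed rank and determinant and with $c_2\cdot H$ bounded above form a bounded family \cite{Ma}, \cite[Theorem 4.4]{La}. So the sheaves $\E$ are bounded.

A subsheaf of $\E$ with quotient of dimension $\le1$ is slope stable, and its double dual is $\E$. Since $\E$ is simple, the map
\[
Q_{n+\chi(\E)}(\E,z)\to\M_n
\]
is injective. It is therefore a homeomorphism onto the fiber over $(\E,z)$. By Theorem \ref{quot} with $k=0$, all fibers are nonempty for $n\gg0$.

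Let $\mathcal R_{n,n'}\subset\M_n\times\M_{n'}$ be the set of pairs with the same image in $\Uhl$. We claim that it is closed. It is the image of a finite type parameter space of triples $(E\subset\E\supset E')$, so it suffices to consider limits of such triples over a punctured curve.

After a finite base change, $\E$ extends to a flat family with slope stable torsion free special fiber $\E_0$, because its own moduli space is projective. The two quotients extend flatly, by properness of the Quot scheme. Their special fibers have the same cycle. The kernels $E_0,E_0'\subset\E_0$ are slope stable, so they are the limits in $\M_n$ and $\M_{n'}$. Both have double dual $\E_0^{\vee\vee}$, and
\[
[\E_0^{\vee\vee}/E_0]=[\E_0^{\vee\vee}/\E_0]+[\E_0/E_0]=[\E_0^{\vee\vee}/E_0'].
\]
This proves the claim.

As $\mathcal R_{n,n}$ is closed, the quotient topology on $\Uhl$ is compact and Hausdorff. For $n,n'\gg0$, the compact space $\mathcal R_{n,n'}$ surjects onto both $\M_n$ and $\M_{n'}$. So the two quotient topologies agree.

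By coprimality, $X\times\M_n$ carries a universal sheaf $\mathbb E$. Choose $x\in X$, and define descendents by (\ref{tau}) with $\ch(\FF)$ replaced by
\[
-\ch(\mathbb E)\cdot\exp\big(-\pi^*c_1(\mathbb E|_{x\times\M_n})/r\big),
\]
where the restriction is taken in $K$-theory. The determinant of the universal kernel on a Quot scheme of quotients of dimension $\le 1$ is pulled back from $X$. So on the fiber over $(\E,z)$ this class restricts to $\ch(\FF)-\pi_X^*\ch(\E)$, and descendents restrict to descendents. The argument of Section \ref{LH} now applies to $\M_n\to\Uhl$, with sheaf cohomology on $\Uhl$. \qed

\subsection{Proof of Theorem \ref{virtual}}
Apply Theorem \ref{main} with $k=2d$. For $j\le2d$ and $n\gg0$, it identifies $H_j(I_n(X,\beta))$ with the dual of the degree $j$ part of $H^*(\Chow(X,\beta))\otimes\DD$. In particular the integrals (\ref{integrals}) determine the virtual class.

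Shen \cite{Sh} proves that, under the identification of rational algebraic cobordism with twisted Chow theory, the virtual cobordism class equals
\[
\mathrm{Td}_{\mathbf t}^{-1}(-T^{\vir})\cap[I_n(X,\beta)]^{\vir}.
\]
Here $\mathrm{Td}_{\mathbf t}^{-1}$ is the universal multiplicative class, with coefficients in $\QQ[\mathbf t]\cong\Omega_*(\mathrm{pt})_\QQ$. The cycle class of this expression is the image meant in the theorem. He also shows that the Chern classes of $T^{\vir}$ are polynomials in descendents, by an argument which applies to both stable pairs and ideal sheaves. So each coefficient is a homology class of degree $\le2d$ whose pairings with $H^*(\Chow(X,\beta))\otimes\DD$ are linear combinations of the integrals (\ref{integrals}). \qed

\subsection{Examples}
We illustrate the results on $X=\PP^3$. The algebra $\DD$ has two generators of degree 2, three of degree 4, and four in each higher even degree.

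\medskip
\noindent (a). Let $\beta$ be the class of a line. The Chow variety is the Grassmannian of lines, and (\ref{poincare}) becomes
\[
\frac{1+t^2+2t^4+t^6+t^8}{(1-t^2)^2(1-t^4)^3\prod_{m\ge3}(1-t^{2m})^4}=1+3t^2+10t^4+25t^6+\cdots .
\]

\medskip
\noindent (b). Let $z=2L$ for a fixed line $L$. The Cohen--Macaulay curves with cycle $z$ and $\chi=a+1$ correspond to morphisms $\PP^1\to\PP^1$ of degree $a$. The classes of these spaces in the Grothendieck ring are $1+\mathbb L$ for $a=0$ and $\mathbb L^{2a+1}-\mathbb L^{2a-1}$ for $a\ge1$. Their sum over $a\le a_0$ is
\[
1+\mathbb L^{2a_0+1}.
\]
The contributions of different arithmetic genera cancel in low degrees. This agrees with Theorem \ref{quot}, by which the cycles $2L$ and $L$ have fibers with the same stable cohomology.

\subsection{Stable pairs}
Theorem \ref{main} is false for the moduli spaces $P_n(X,\beta)$ of stable pairs. Let $X$ be the blow-up of $\PP^3$ along two disjoint lines, and let $\beta$ be the sum of the two classes of exceptional fibers. Then $P_n(X,\beta)$ has $n-1$ connected components, since points cannot pass from one curve to the other. In $I_n(X,\beta)$ they can move through $X$. A weaker regularity may still hold.

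\begin{question}
Is $\sum_n b_k(P_n(X,\beta))\,q^n$ a rational function of $q$ for every fixed $k$?
\end{question}

\end{document}
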